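\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{algo}[theo]{Algorithm}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\M}{\mathbf M}
\newcommand{\G}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\title[Units and factorization of Mahler values]{Mahler's method, units and factorization: the multiplicative structure of Mahler values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be the ring generated by the values of Mahler functions at algebraic points. It contains every real number whose expansion in some integer base is produced by a finite automaton. We prove that $\M$ is a unique factorization domain. Its units are, up to algebraic factors, the finite products of numbers of the form $\prod_{n\geq0}r(\alpha^{q^n})$, where $r$ is a rational function. We deduce a characterization of the irrational automatic numbers whose reciprocal is automatic. We also show that one can decide whether a given value of a Mahler function is a unit, and whether the reciprocal of a given automatic number is automatic.
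\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $q\geq2$. A series $f\in\Q[[z]]$ is an \emph{$M_q$-function} when $f(z)$, $f(z^q)$, $f(z^{q^2}),\ldots$ span a finite-dimensional space over $\Q(z)$. Such a series defines a meromorphic function in the open unit disc. For an algebraic number $\alpha$ with $0<|\alpha|<1$, we let $\M_{q,\alpha}$ be the set of numbers $f(\alpha)$, where $f$ is an $M_q$-function with no pole at $\alpha$. This set is a $\Q$-algebra, and we write $\M$ for the subring of $\mathbb C$ generated by all the $\M_{q,\alpha}$.

A real number is \emph{$(k,b)$-automatic} if its digits in base $b$ form a $k$-automatic sequence (see \cite{AS}), and \emph{automatic} if this holds for some $k$ and $b$. The $(k,b)$-automatic numbers belong to $\M_{k,1/b}$. They form a $\mathbb Q$-vector space \cite{Le}, whose irrational elements are transcendental \cite{AB}. We shall rely on three results of Mahler's method.

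\begin{itemize}
\item[(A)] Let $f_1,\ldots,f_n\in\Q[[z]]$ be linearly independent over $\Q(z)$. Assume that the column $\mathbf f$ of these series satisfies $\mathbf f(z)=P(z)\mathbf f(z^q)$, where $P\in\mathrm{GL}_n(\Q(z))$ is defined and invertible at every $\alpha^{q^j}$, $j\geq0$. Then $f_1(\alpha),\ldots,f_n(\alpha)$ are linearly independent over $\Q$ (\cite{Ph} and \cite[Th\'eor\`eme 1.4]{AF1}).

\medskip

\item[(B)] If $\alpha$ is rational, then values at $\alpha$ of $M_q$-functions with rational coefficients are linearly independent over $\Q$ as soon as they are so over $\mathbb Q$ \cite[Th\'eor\`eme 1.7]{AF1}.

\medskip

\item[(C)] Call $(q,\alpha)$ and $(q',\alpha')$ equivalent if $q,q'$ are multiplicatively dependent and so are $\alpha,\alpha'$. The algebra $\M_{q,\alpha}$ depends only on the class of $(q,\alpha)$, and $\M$ is the tensor product over $\Q$ of these algebras, one for each class \cite[Theorem 1.1]{AF3}.
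\end{itemize}

These results govern the relations between given elements of $\M$. They do not say whether a number such as $1/\xi$ or $\sqrt\xi$ belongs to $\M$ when $\xi$ does, since a negative answer has to exclude all Mahler equations at once. Lehr, Shallit and Tromp \cite{LST} showed that the $(k,b)$-automatic numbers are not closed under taking reciprocals, which leaves the problem of finding those whose reciprocal is automatic. For the parallel ring of values of $E$-functions, Fischler and Rivoal \cite{FR} recently proved that it is neither a field nor factorial, and they state a conjecture describing its units. We know of no earlier proof even that $\M$ is not a field. The purpose of this paper is to determine the multiplicative structure of $\M$ completely.

Some units are easy to write down. For $r\in\Q(z)$ with $r(0)=1$, the series
$$
\Pi_{r,q}(z):=\prod_{n\geq0}r(z^{q^n})
$$
and its inverse $\Pi_{1/r,q}$ are $M_q$-functions. We call $\Pi_{r,q}(\alpha)$ a \emph{product value} when no $\alpha^{q^n}$ is a zero or a pole of $r$.

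\begin{theo}\label{th:units}
The units of $\M$ are the numbers $c\,\pi_1\cdots\pi_s$, where $c\in\Q^\times$ and the $\pi_i$ are product values. An element of $\M_{q,\alpha}$ is a unit of $\M$ if and only if it is a nonzero algebraic multiple of a product value $\Pi_{r,q^\ell}(\beta)$, with $\beta^m=\alpha$ and $\ell,m\geq1$.
\end{theo}

Factorization behaves better than for values of $E$-functions.

\begin{theo}\label{th:ufd}
The ring $\M$ and the rings $\M_{q,\alpha}$ are unique factorization domains.
\end{theo}

We obtain explicit numbers that are not polynomials, with algebraic coefficients, in automatic numbers of any bases.

\begin{coro}\label{cor:examples}
\begin{itemize}
\item[(a)] If $\xi\in\M$ is transcendental, then $1/(\xi-c)\in\M$ for at most one algebraic number $c$.
\item[(b)] The reciprocal of the Prouhet--Thue--Morse constant $\tau=\sum_{n\geq0}t_n2^{-n-1}$ does not belong to $\M$.
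\item[(c)] The number $\kappa=\sum_{n\geq0}2^{-2^n}$ is a prime element of $\M$. Hence, for $a\in\mathbb Q$, we have $\kappa^a\in\M$ only if $a$ is a nonnegative integer.
\end{itemize}
\end{coro}

An irrational number and its reciprocal can nevertheless both be automatic. To see this, evaluate at $1/b$ the identity
$$
\prod_{n\geq0}(1+z^{4^n})\cdot\prod_{n\geq0}(1+z^{2\cdot4^n})=\frac1{1-z}\,,
$$
in which both factors have coefficients $0$ and $1$. Every example comes from an identity of this kind.

\begin{theo}\label{th:auto}
Let $\xi$ be an irrational $(k,b)$-automatic number. The following are equivalent.
\begin{itemize}
\item[(i)] The number $1/\xi$ is automatic.
\item[(ii)] The number $1/\xi$ is $(k,b)$-automatic.
\item[(iii)] There are a power $p$ of $k$, an integer $m\geq1$, a number $c\in\Q^\times$ and polynomials $B,C\in\Q[z]$ with constant term $1$, such that $\xi=c\,\Pi_{B,p}(b^{-1/m})$, the series $\Pi_{B,p}$ and $\Pi_{C,p}$ have only finitely many distinct coefficients, and $\Pi_{B,p}\Pi_{C,p}$ is a rational function.
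\end{itemize}
In (iii), the zeros of $B$ and $C$ are necessarily roots of unity whose order is not coprime to $k$.
\end{theo}

We do not list the pairs $(B,C)$, but the criteria of Theorems \ref{th:units} and \ref{th:auto} can be tested. An $M_q$-function is specified by an equation together with enough Taylor coefficients to single it out.

\begin{algo}\label{algo:unit}
Given an $M_q$-function $f$ and an algebraic number $\alpha$, $0<|\alpha|<1$, which is not a pole of $f$, one can decide whether $f(\alpha)$ is a unit of $\M$. If it is, one can write it as in Theorem \ref{th:units}.
\end{algo}

\begin{algo}\label{algo:auto}
Given a finite automaton producing the base-$b$ expansion of an irrational number $\xi$, one can decide whether $1/\xi$ is automatic.
\end{algo}

In Section \ref{sec:group} we turn (A) into an action of a connected group on the ring of numbers $\M_{q,\alpha}$. The link between specialization theorems such as (A), Galois groups and quasi-homogeneous varieties is due to Andr\'e \cite{An} for differential equations. For Mahler equations, see Philippon \cite{Ph} and Nagy and Szamuely \cite{NS}. Theorems \ref{th:units}, \ref{th:ufd} and \ref{th:auto} are proved in Sections \ref{sec:units}, \ref{sec:ufd} and \ref{sec:auto}. The two algorithms, which call on procedures from \cite{AF2} and \cite{CDDM}, are described in Section \ref{sec:algo}.

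\section{Action of a connected group on Mahler values}\label{sec:group}

We fix $q$, $\alpha$ and a logarithm of $\alpha$, which defines $\alpha^a$ for $a\in\mathbb Q$. We set
$$
A:=\M_{q,\alpha},\qquad K:=\bigcup_{m\geq1}\Q(z^{1/m}),\qquad L:=\bigcup_{m\geq1}\Q((z^{1/m})).
$$
Let $\sigma$ and $\gamma$ be the automorphisms of $L$ given termwise by $\sigma(z^a)=z^{qa}$ and $\gamma(z^a)=e^{2i\pi a}z^a$. Both preserve $K$. For $N\geq1$, the only elements fixed by $\sigma^N$ are the constants.

A \emph{stable space} is a finite-dimensional $K$-subspace $V\subset L$ such that $\sigma^\ell V=V$ for some $\ell\geq1$. Sums and products of stable spaces are stable. A stable space has a basis made of $M_q$-functions of some variable $t=z^{1/m}$, and every such function lies in a stable space. Its elements can therefore be evaluated at $\alpha$, by setting $t=\alpha^{1/m}$. We let $V(\alpha)$ be the set of values at $\alpha$ of the elements of $V$ that have no pole there. By (C), the ring $A$ is the union of the $V(\alpha)$.

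The next lemma is known (see \cite{Ro}). We include its short proof.

\begin{lem}\label{lem:ext}
Let $K'/K$ be a finite field extension. If $\sigma^N$ extends to an automorphism of $K'$ for some $N\geq1$, then $K'=K$.
\end{lem}

\begin{proof}
We have $K'=K_0\otimes_{\Q(t)}K$, where $t=z^{1/m}$ and $K_0$ is the function field of a finite cover of the $t$-line. Each $w\in\mathbb C$ with $e^w\in\Q$ defines a place $z^a\mapsto e^{aw}$ of $K$, unramified over $\Q(t)$. Let $\Sigma$ be the set of those $w$ at which $K'/K$ ramifies. Then $w\in\Sigma$ exactly when $e^{w/m}$ is a branch point of the cover. Thus $\Sigma$ is a finite union of cosets of $2i\pi m\mathbb Z$. By assumption it is also stable under division by $q^N$. Since it cannot accumulate at $0$, it contains no nonzero element, so it is empty. The cover is thus unramified outside $0$ and $\infty$, and $K_0$ is generated by a root of $t$.
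\end{proof}

Consider the following category $\CC$. An object is a finite-dimensional $K$-space $M$ with a bijective $\sigma^\ell$-semilinear map $\varphi$, for some $\ell\geq1$. When $\ell$ divides $N$, we write $\varphi_N:=\varphi^{N/\ell}$. A morphism is a $K$-linear map that commutes with $\varphi_N$ for all sufficiently divisible $N$. With the usual tensor product and dual, $\CC$ is a rigid abelian tensor category, and the endomorphism ring of its unit object is $\Q$. Stable spaces are objects of $\CC$. Their inclusions and the multiplication maps $V\otimes V'\to VV'$ are morphisms.

Let $\mathfrak o\subset K$ be the ring of functions with no pole at $\alpha$. It is a discrete valuation ring with residue field $\Q$. Since $|\alpha|<1$, every $P\in\mathrm{GL}_n(K)$ satisfies
\begin{equation}\label{eq:regular}
\sigma^N(P)\in\mathrm{GL}_n(\mathfrak o)\quad\text{for all large }N.
\end{equation}
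Let $\mathbf e$ be a basis of an object $M$. Applying \eqref{eq:regular} to the matrix of $\varphi$ and to matrices of change of basis, we see that the $\mathfrak o$-span $M_\alpha$ of $\varphi_N(\mathbf e)$, for $N$ a large multiple of $\ell$, depends neither on $N$ nor on $\mathbf e$. In the same way, morphisms respect these lattices. We set
$$
\omega(M):=M_\alpha\otimes_{\mathfrak o}\Q.
$$
Bases adapted to a subobject show that $\omega$ is exact, and product bases show that it is a tensor functor. It preserves dimensions, so it is faithful. By \cite[Theorem 2.11]{DM}, it identifies $\CC$ with the category of finite-dimensional representations of an affine group scheme $\G$ over $\Q$.

\begin{prop}\label{prop:action}
The group $\G$ is connected, and it acts on $A$ by $\Q$-algebra automorphisms. For every stable space $V$, evaluation at $\alpha$ gives an isomorphism of $\G$-modules $\omega(V)\simeq V(\alpha)$. The map $V\mapsto V(\alpha)$ is an isomorphism of ordered sets from the stable spaces onto the finite-dimensional $\G$-submodules of $A$.
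\end{prop}

\begin{proof}
Let $f_1,\ldots,f_n\in\Q[[t]]$ be a basis of $V$, where $t=z^{1/m}$ is chosen so that the matrix of $\sigma^\ell$ has entries in $\Q(t)$. If $N$ is a large multiple of $\ell$, then (A) applies at the point $\alpha^{q^N/m}$. Hence the functions $\sigma^Nf_i$ take linearly independent values at $\alpha$. Looking at the leading term at $\alpha$, we see that $\sum c_i\sigma^Nf_i$, with $c_i\in K$, has no pole there if and only if all the $c_i$ lie in $\mathfrak o$. So $V_\alpha$ is the set of elements of $V$ with no pole at $\alpha$, and evaluation induces an isomorphism $\omega(V)\simeq V(\alpha)$.

These isomorphisms commute with inclusions and with multiplication. They therefore define an action of $\G$ on the algebra $A=\bigcup V(\alpha)$. A finite-dimensional submodule of $A$ lies in some $V(\alpha)$, and the submodules of $V(\alpha)$ correspond to the subobjects of $V$. This gives the last assertion.

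Finally, let $\Gamma$ be a finite quotient of $\G$. The algebra of functions on $\Gamma$ is $\omega(E)$ for a commutative algebra $E$ in $\CC$. The trace form of $E$ is nondegenerate, as this can be tested after applying $\omega$. So $E$ is a product of finite extensions of $K$. For $N$ sufficiently divisible, $\varphi_N$ is a ring automorphism that fixes every idempotent. By Lemma \ref{lem:ext}, the idempotents span $E$ over $K$. Thus $E$ is a sum of unit objects, and $\Gamma$ is trivial.
\end{proof}

From now on, $R$ and $R'$ denote finitely generated $\G$-stable subalgebras of $A$. These exhaust $A$, and $\G$ acts on each of them through a connected linear algebraic group.

\section{Determination of the units}\label{sec:units}

We use two facts due to Rosenlicht \cite[\S1]{KKV}. If $X$ and $Y$ are irreducible varieties over $\Q$, then $\OO(X)^\times/\Q^\times$ is finitely generated, and
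\begin{equation}\label{eq:rosenlicht}
\OO(X\times Y)^\times=\OO(X)^\times\cdot\OO(Y)^\times.
\end{equation}
A nonzero vector is \emph{semi-invariant} if $\G$ acts on it through a character.

\begin{prop}\label{prop:units}
For a nonzero $x\in A$, the following are equivalent.
\begin{itemize}
\item[(i)] The number $x$ is a unit of $A$.
\item[(ii)] The number $x$ is semi-invariant.
\item[(iii)] The number $x$ is an algebraic multiple of a product value $\Pi_{r,q^\ell}(\alpha^{1/m})$.
\end{itemize}
Moreover, two semi-invariants of $A$ with the same character are proportional.
\end{prop}

\begin{proof}
Assume (i). Choose $R$ containing $x$ and $1/x$, and let $G$ be the image of $\G$ acting on $R$. The function $(g,y)\mapsto x(g^{-1}y)$ is a unit on $G\times\Spec R$, so \eqref{eq:rosenlicht} gives (ii).

Assume (ii). Then $\Q x=D(\alpha)$ for a stable line $D=Kf$. We may take $f\in1+t\Q[[t]]$, with $t=z^{1/m}$ and $r:=f/\sigma^\ell f\in\Q(t)$. Then $r(0)=1$ and $f=\Pi_{r,q^\ell}(t)$. Replace $f$ by $\sigma^Nf$, with $N$ a large multiple of $\ell$. The new function $r$ has no zero or pole in the disc $|t|\leq|\alpha|^{1/m}$, and we get (iii). That (iii) implies (i) is clear.

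Two semi-invariants with the same character come from isomorphic stable lines. These have generators $f$ and $g$ with $\sigma^Nf/f=\sigma^Ng/g$ for some $N\geq1$. Then $f/g$ is constant and the lines coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:units}]
By (C), a unit of $\M$ and its inverse lie in a finite tensor product of finitely generated subalgebras of the various $\M_{q,\alpha}$. By \eqref{eq:rosenlicht}, this unit is a product of units of these algebras, and Proposition \ref{prop:units} applies to each factor. Since $\M$ is a free $A$-module, an element of $A$ that is invertible in $\M$ is invertible in $A$. The second assertion follows.
\end{proof}

The stable lines form a group under multiplication, which $D\mapsto D(\alpha)$ identifies with $A^\times/\Q^\times$. This group embeds in the character group of $\G$. It is therefore torsion-free, and distinct stable lines are linearly independent.

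Both $\sigma$ and $\gamma$ act on this group. For $\gamma$, note that if $\zeta$ is a root of unity, then $(\zeta^{p^n})_n$ is eventually periodic, say with period $d$. The quotient of $\Pi_{r,p}(\zeta t)$ by its image under $t\mapsto t^{p^d}$ is then rational.

\begin{lem}\label{lem:descent}
A stable line $D$ fixed by $\sigma^\ell$ and $\gamma^m$ is generated by some $\Pi_{r,q^\ell}(t)$, with $t=z^{1/m}$ and $r\in\Q(t)$.
\end{lem}

\begin{proof}
Take a generator of $D$ of valuation $0$ and constant term $1$, and let $f$ be the average of its finitely many images under the powers of $\gamma^m$. Then $f\in D$ and $f\in1+t\Q[[t]]$. The element $r=f/\sigma^\ell f$ lies in $K\cap\Q((t))=\Q(t)$, and $f=\Pi_{r,q^\ell}(t)$.
\end{proof}

In \cite{FR}, unique factorization fails because $e$ has roots of every order. The next lemma excludes this phenomenon.

\begin{lem}\label{lem:sat}
If $\Gamma$ is a finitely generated subgroup of $A^\times/\Q^\times$, then the torsion subgroup of $(A^\times/\Q^\times)/\Gamma$ is finite.
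\end{lem}

\begin{proof}
We view $\Gamma$ as a group of stable lines. For suitable $p=q^\ell$ and $t=z^{1/m}$, it is generated by the lines of $\Pi_{r_1,p}(t),\ldots,\Pi_{r_s,p}(t)$. Let $E\subset\Q^\times$ be the set of zeros and poles of the $r_i$, let $n$ be its cardinality, and set
$$
E':=\{y^{p^j}: y\in E,\ 1\leq j\leq n+1\}.
$$
Let $D$ be a stable line with $D^e\in\Gamma$ for some $e\geq1$. As there is no torsion, $D$ is fixed by $\sigma^\ell$ and $\gamma^m$. By Lemma \ref{lem:descent}, it is generated by some $f=\Pi_{r,p}(t)$. We have $f^e=S\prod_i\Pi_{r_i,p}^{a_i}$ with $S\in\Q(t)$ and $S(0)=1$, whence
\begin{equation}\label{eq:power}
r(t)^e=\frac{S(t)}{S(t^p)}\prod_i r_i(t)^{a_i}.
\end{equation}
In particular, $\ord_yS\equiv\ord_{y^p}S\pmod e$ for every $y\in\Q^\times\setminus E$.

We claim that $e$ divides $\ord_xS$ for every $x\in\Q^\times\setminus E'$. At most one $p$-th root of $x$ is periodic under $y\mapsto y^p$. Choose another one. Its iterated $p$-th roots are pairwise distinct and form an infinite $p$-ary tree. No vertex of depth at most $n$ lies in $E$, and one of the $p^n>n$ subtrees rooted at depth $n$ avoids $E$ altogether. On this infinite subtree we have $\ord_yS\equiv\ord_xS\pmod e$. As $S$ has finitely many zeros and poles, the claim follows.

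So $S=S_0S_1^e$, where $S_0(0)=S_1(0)=1$ and the finite zeros and poles of $S_0$ lie in $E'$. Replacing $f$ by $f/S_1$, we may assume $S=S_0$. By \eqref{eq:power}, the finite zeros and poles of $r$ then lie in $E\cup E'\cup\{y:y^p\in E'\}$. This set is finite and independent of $D$. All such lines $D$ thus belong to one finitely generated group, which proves the lemma.
\end{proof}

\section{Existence of prime factorizations}\label{sec:ufd}

We shall write $A$ as a union of rings of regular functions on homogeneous spaces. Going up this tower, divisors become principal, and prime divisors eventually stop splitting.

\subsection{Homogeneous spaces attached to Mahler values}

The following lemma is our source of new elements of $A$.

\begin{lem}\label{lem:line}
Let $E$ be a finite-dimensional representation of $\G$, and let $G$ be an algebraic quotient through which $\G$ acts on $E$ and on $R$. Let $\mathcal L$ be a $G$-stable $\Frac(R)$-line in $E\otimes\Frac(R)$. Then the line $\Frac(A)\mathcal L$ contains a semi-invariant vector of $E\otimes A$.
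\end{lem}

\begin{proof}
Write $E=\omega(M)$, and choose a nonzero finite-dimensional submodule of $\mathcal L\cap(E\otimes R)$. It is of the form $\omega(M_0)$, where $M_0$ is a subobject of $M\otimes V$ for some stable space $V$. The exterior product $M_0\otimes M_0\to\bigwedge^2M\otimes VV$ is zero, because it is zero after applying $\omega$. So $M_0$ spans an $L$-line $Lw$ in $M\otimes_KL$. For a suitable $N$, the map $\Phi=\varphi_N\otimes\sigma^N$ preserves this line.

Write $\Phi w=cz^au\,w$, where $c\in\Q^\times$, $a\in\mathbb Q$, and $u-1$ has positive valuation. The series
$$
h:=z^{-a/(q^N-1)}\prod_{j\geq0}\sigma^{Nj}(u)
$$
belongs to $L$ and satisfies $h/\sigma^Nh=z^au$. Hence $v:=hw$ satisfies $\Phi v=cv$. It follows that the coordinates of $v$ in a basis of $M$ span a stable space $V'$, and that $Kv$ is a subobject of $M\otimes V'$. Its exterior product with $M_0$ is zero. Any generator of $\omega(Kv)\subset E\otimes V'(\alpha)$ therefore has the required properties.
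\end{proof}

\begin{lem}\label{lem:orbit}
The variety $\Spec R$ has a dense open orbit $\Omega_R$, and $R\subset\OO(\Omega_R)\subset A$. If $R\subset R'$, the induced morphism $\Omega_{R'}\to\Omega_R$ is smooth and surjective.
\end{lem}

\begin{proof}
Let $x\in\Frac(R)$ be invariant and nonzero. Apply Lemma \ref{lem:line} to the line spanned by $(1,x)$, with $E$ trivial. We get semi-invariants $y$ and $xy$ of $A$ with the same character, so $x\in\Q$. By Rosenlicht's theorem on rational invariants \cite{Ros}, there is a dense open orbit.

Now let $x\in\OO(\Omega_R)$, and let $W\subset\OO(\Omega_R)$ be a finite-dimensional submodule containing $1$ and $x$. The inclusion of $W$ in $\Frac(R)$ is an invariant vector of $W^\vee\otimes\Frac(R)$. By Lemma \ref{lem:line}, its product with some $y\in\Frac(A)$ is a semi-invariant vector of $W^\vee\otimes A$. Thus $yW\subset A$, and $y=y\cdot1$ is semi-invariant. By Proposition \ref{prop:units}, $y$ is a unit, so $x\in A$.

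A dominant equivariant morphism maps the dense orbit onto the dense orbit. It is smooth there, by generic smoothness and homogeneity.
\end{proof}

\begin{lem}\label{lem:pic}
Every line bundle on $\Omega_R$ becomes trivial on $\Omega_{R'}$ for some $R'\supset R$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be such a bundle, and let $G$ be the image of $\G$ acting on $R$. There is a connected finite cover $\widetilde G\to G$ for which $\mathcal N$ is linearizable \cite[\S\S2.4 and 4.6]{KKLV}. As $\Omega_R$ is quasi-affine, $\mathcal N$ has a nonzero section. This section generates a finite-dimensional $\widetilde G$-module $W$, which has no base point by homogeneity. So $\mathcal N^{-1}$ is the pullback of the tautological bundle under an equivariant morphism $\psi$ from $\Omega_R$ to the space of lines in $W^\vee$. The finite kernel of $\widetilde G\to G$ acts on $\mathcal N$ by constant scalars. Hence $\G$ acts on the algebra $\End(W)$.

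This action comes from a linear action of $\G$ on $W$. Indeed, $\End(W)=\omega(\mathcal A)$ for an algebra $\mathcal A$ in $\CC$. The map $\mathcal A\otimes\mathcal A^{\rm op}\to\End_K(\mathcal A)$ is bijective after applying $\omega$, so $\mathcal A$ is central simple over $K$. By Tsen's theorem, $\mathcal A=\End_K(M)$ for some $K$-space $M$. For $N$ sufficiently divisible, $\varphi_N$ is a ring automorphism of $\mathcal A$. By the Skolem--Noether theorem, it is conjugation by a $\sigma^N$-semilinear bijection of $M$. This makes $M$ an object of $\CC$, and $\End(\omega(M))\simeq\End(W)$ as $\G$-algebras. The latter isomorphism is induced by a linear isomorphism $\omega(M)\simeq W$, which gives the action.

The generic value of $\psi$ is now a stable line in $W^\vee\otimes\Frac(R)$. Lemma \ref{lem:line} provides a semi-invariant vector $v\in W^\vee\otimes R'$ proportional to it, for some $R'\supset R$. The zero set of $v$ is a proper closed stable subset, so it misses $\Omega_{R'}$. Thus $v$ trivializes the pullback of $\mathcal N^{-1}$.
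\end{proof}

We say that $R$ is \emph{closed} if $\Frac(R)$ is algebraically closed in $\Frac(A)$. In that case, for every $R'\supset R$, the generic fibre of $\Omega_{R'}\to\Omega_R$ is geometrically irreducible. By homogeneity, all its fibres are irreducible.

\begin{lem}\label{lem:closed}
Every $R$ is contained in a closed $R'$.
\end{lem}

\begin{proof}
Set $F=\Frac(R)$. Since $A$ is countable, it is the union of an increasing sequence of finitely generated stable subalgebras $R_n\supset R$. Let $F_n$ be the algebraic closure of $F$ in $\Frac(R_n)$, and let $S_n$ be the integral closure of $R$ in $F_n$. The elements of $S_n$ are regular on the smooth variety $\Omega_{R_n}$. So $S_n$ is a finitely generated stable subalgebra of $A$, with fraction field $F_n$. The morphism $\Omega_n:=\Omega_{S_n}\to\Omega_R$ is equivariant between homogeneous spaces of the same dimension, so it is finite and \'etale. It suffices to bound its degree $[F_n:F]$.

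Let $G$ and $G_n$ be the images of $\G$ acting on $R$ and $S_n$, and write $\Omega_R=G/H$. The kernel $Z_n$ of $G_n\to G$ embeds in $\mathrm{Aut}(F_n/F)$. It is finite and normal in a connected group, hence central and abelian. The quotient $\Omega_n/Z_n$ is homogeneous under $G$ and finite over $G/H$, so its degree is at most $[H:H^\circ]$. The fields $F_n^{Z_n}$ increase, and are therefore eventually constant. Thus, for large $n$, the variety $\Omega_n$ is an \'etale Galois cover, with group $Z_n$, of a fixed homogeneous space $\Omega'$.

For each character $\chi$ of $Z_n$, choose an eigenvector $y_\chi\in F_n^\times$. Its divisor is $Z_n$-invariant, so it descends to $\Omega'$. The class of the descended divisor depends only on $\chi$. This defines a homomorphism from the dual of $Z_n$ to the torsion subgroup of $\Pic(\Omega')$. That subgroup is finite, because the Picard group of a homogeneous space is finitely generated \cite[Proposition 3.2]{KKV}. If $\chi$ is in the kernel, we can take $y_\chi$ in $\OO(\Omega_n)^\times\subset A^\times$. So the kernel embeds in the torsion subgroup of $A^\times/\OO(\Omega')^\times$, which is finite by Lemma \ref{lem:sat}. The order of $Z_n$ is therefore bounded.
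\end{proof}

\subsection{Proofs of Theorem \ref{th:ufd} and Corollary \ref{cor:examples}}

\begin{proof}[Proof of Theorem \ref{th:ufd}]
Write $\M=\bigotimes_iA_i$ as in (C). Consider the products $\Omega=\prod_i\Omega_{R_i}$, where $R_i\subset A_i$ and $R_i=\Q$ for all but finitely many $i$. They form a projective system of smooth irreducible varieties. By Lemma \ref{lem:orbit}, $\M$ is the union of the rings $\OO(\Omega)=\bigotimes_i\OO(\Omega_{R_i})$.

Let $x\in\M$ be nonzero. By Lemma \ref{lem:closed}, we have $x\in\OO(\Omega)$ for some $\Omega$ in which all the $R_i$ are closed. Every transition map $\Omega'\to\Omega$ is then smooth and surjective with irreducible fibres, so it pulls prime divisors back to prime divisors. Let $\sum_je_j\Delta_j$ be the divisor of $x$ on $\Omega$, the $\Delta_j$ being prime.

Each $\Omega_{R_i}$ is the image of a connected linear group, hence unirational. A smooth projective compactification $X_i$ thus satisfies $H^1(X_i,\OO)=0$. By \cite[Exercise III.12.6]{Ha}, we have $\Pic(\prod_iX_i)=\bigoplus_i\Pic(X_i)$. So every line bundle on $\Omega$ is a tensor product of bundles coming from the factors. By Lemma \ref{lem:pic}, there is an $\Omega'$ above $\Omega$ on which the pullback of each $\Delta_j$ is the divisor of some $p_j\in\OO(\Omega')$.

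On every $\Omega''$ above $\Omega'$, the divisor of $p_j$ is prime. As $\Omega''$ is normal, $p_j$ generates a prime ideal of $\OO(\Omega'')$. Hence $p_j$ is a prime element of $\M$. The function $x/\prod_jp_j^{e_j}$ has no zero or pole on $\Omega'$, so it is a unit. Every nonzero element of $\M$ is thus a unit times a product of prime elements. The same proof, with a single factor, applies to $\M_{q,\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Pairwise nonproportional units of $A$ have distinct characters, so they are linearly independent over $\Q$. By (C) and Theorem \ref{th:units}, the same holds in $\M$. If $\xi$ is transcendental and $c\neq c'$, the numbers $1$, $\xi-c$ and $\xi-c'$ are pairwise nonproportional and linearly dependent. This proves (a). Since $2-4\tau=\prod_{n\geq0}(1-2^{-2^n})$ is a unit, (b) follows.

For (c), take $q=2$, $\alpha=1/2$ and $f=\sum_{n\geq0}z^{2^n}$. We have $f\notin K$ and $\sigma^\ell f-f\in K$ for every $\ell$. The space $V=K+Kf$ is stable. If a line $K(f+s)$, $s\in K$, were stable, then $f+s$ would be fixed by a power of $\sigma$, which is impossible. So $K$ is the only stable line in $V$, and no $\kappa-c$ with $c\in\Q$ is a unit. The algebra $R=\Q[\kappa]$ is stable, and Lemma \ref{lem:orbit} now forces $\Omega_R=\mathbb A^1$. The affine line has no nontrivial connected finite \'etale cover, so the proof of Lemma \ref{lem:closed} shows that $R$ is closed. The divisor of $\kappa$ on $\Omega_R$ is a single point, and $\kappa$ is prime by the preceding proof.
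\end{proof}

\section{Determination of the automatic numbers with automatic reciprocal}\label{sec:auto}

We take $q=k$ and $\alpha=1/b$, with the real logarithm. Let $p$ be a power of $k$ and let $t=z^{1/m}$. For $0\leq j<p$, the section operators are defined by $\Lambda_j(\sum a_nt^n)=\sum a_{pn+j}t^n$. We call a series in $\Q[[t]]$ \emph{automatic} if its sequence of coefficients is $k$-automatic, that is, if its orbit under the $\Lambda_j$ is finite. Automatic series form a $\Q[t]$-module stable under the $\Lambda_j$. For $s\in\Q(t)$ we have
\begin{equation}\label{eq:section}
\Lambda_j(s\,\Pi_{r,p})=\Lambda_j(sr)\,\Pi_{r,p}\in\Q(t)\,\Pi_{r,p}.
\end{equation}
If $B$ is a polynomial, \eqref{eq:section} shows that the orbit of $\Pi_{B,p}$ spans a finite-dimensional $\Q$-space. So $\Pi_{B,p}$ is automatic exactly when it has finitely many distinct coefficients.

\begin{lem}\label{lem:module}
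Let $\Pi=\Pi_{r,p}(t)$.
\begin{itemize}
\item[(a)] Every nonzero finitely generated $\Q[t]$-submodule of $\Q(t)\Pi\cap\Q[[t]]$ that is stable under the $\Lambda_j$ is generated by some $\Pi_{B,p}$ with $B\in\Q[t]$.
\item[(b)] If the line $(K\Pi)(\alpha)$ contains a nonzero $(k,b)$-automatic number, then $\Q(t)\Pi$ contains an automatic series $\Pi_{B,p}$ with $B\in\Q[t]$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The module is free of rank one. Let $h$ be a generator. Then $h(t)=\sum_jt^j(\Lambda_jh)(t^p)=B(t)h(t^p)$ for some polynomial $B$. Comparing valuations gives $h(0)\neq0$ and $B(0)=1$. Thus $h=h(0)\Pi_{B,p}$.

(b) Write the number as $f(1/b)$, where $f\in\mathbb Z[[z]]$ has $k$-automatic coefficients. Let $f_1,\ldots,f_n$ be the orbit of $f$ under the section operators modulo $k$, and let $V$ be their $K$-span. We have $V\subset\sigma V$, so $V$ is stable. By Proposition \ref{prop:action}, $\Pi\in V$. As $\Pi$ is fixed by $\gamma^m$, it lies in the $\Q(t)$-span of the automatic series $f_i(t^m)$. Clearing denominators, we find a nonzero automatic series $g\in\Q(t)\Pi$. By \eqref{eq:section}, assertion (a) applies to the module generated by the orbit of $g$.
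\end{proof}

\begin{lem}\label{lem:roots}
Let $B,C\in\Q[t]$ have constant term $1$, and assume that $S=\Pi_{B,p}\Pi_{C,p}$ is rational. Then the finite zeros and poles of $S$ are roots of unity. The zeros of $BC$ are roots of unity that are not periodic under $x\mapsto x^p$.
\end{lem}

\begin{proof}
For $x\in\Q^\times$ we have $\ord_xS-\ord_{x^p}S=\ord_x(BC)\geq0$. If $x$ is not a root of unity, it lies on a two-sided orbit made of distinct points. Along this orbit, the order of $S$ is monotonic and almost always zero, so it vanishes identically. Thus $\ord_xS=\ord_x(BC)=0$. If $x$ is periodic, summing over its cycle gives $\ord_x(BC)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:auto}]
A root of unity is periodic under $x\mapsto x^p$ exactly when its order is coprime to $k$. The last assertion thus follows from Lemma \ref{lem:roots}.

Clearly (ii) implies (i). Conversely, assume that $1/\xi$ is $(k',b')$-automatic. Since $\xi$ is transcendental, the relation $\xi\cdot(1/\xi)=1$ and (C) show that $(k,1/b)$ and $(k',1/b')$ are equivalent. Replacing $k$ or $b$ by one of its powers does not change the set of $(k,b)$-automatic numbers \cite[\S\S6.6 and 6.8]{AS}. This gives (ii).

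Assume (ii). Then $\xi$ is a unit, so $\Q\xi=(K\Pi)(\alpha)$ for some $\Pi=\Pi_{r,p}(t)$, and $\Q\xi^{-1}=(K\Pi^{-1})(\alpha)$. Lemma \ref{lem:module}(b), applied to $\Pi$ and to $\Pi^{-1}$, gives automatic series $\Pi_{B,p}$ and $\Pi_{C,p}$ whose product is rational. By Lemma \ref{lem:roots}, the number $\Pi_{B,p}(b^{-1/m})$ is nonzero. It therefore spans $\Q\xi$, and (iii) holds.

Assume (iii). By Lemma \ref{lem:roots}, $1/\xi$ is an algebraic multiple of $\Pi_{C,p}(b^{-1/m})$. Group the terms of this series according to the value of the coefficient and the class of the exponent modulo $m$. This expresses $1/\xi$ as a $\Q$-linear combination of $(k,b)$-automatic numbers. By \cite{Le}, we can write $1/\xi=\sum_j\theta_jy_j$, where the $y_j$ are $(k,b)$-automatic and $\theta_1=1,\theta_2,\ldots$ are algebraic and linearly independent over $\mathbb Q$. Then $\sum_j\theta_j\,\xi y_j=1$, and each $\xi y_j$ is the value at $1/b$ of an $M_k$-function with rational coefficients. By (B), $\xi y_1=1$, which proves (ii).
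\end{proof}

\begin{rem}
The automatic number $2-4\tau=\Pi_{1-z,2}(1/2)$ is a unit of $\M$. Since $1-z$ vanishes at the fixed point $1$, Lemmas \ref{lem:module} and \ref{lem:roots} show that its reciprocal is not automatic.
\end{rem}

\section{Description of Algorithms \ref{algo:unit} and \ref{algo:auto}}\label{sec:algo}

We use three known procedures.
\begin{itemize}
\item From \cite{AF2}: given a solution of a Mahler system, one can extract from its coordinates a basis of their span over $\Q(z)$, and compute the system satisfied by this basis. Given finitely many $M_q$-functions, one can compute the $\Q$-linear relations between their values at an algebraic point.
\item From \cite{CDDM}: given a linear Mahler operator, one can compute the rational functions $u$ for which $y(t^p)-u(t)y(t)$ is a right factor of it. They fall into finitely many classes modulo the quotients $s(t^p)/s(t)$, $s\in\Q(t)^\times$, and one obtains a representative of each class.
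\item One can decide whether a regular sequence with values in a number field takes finitely many values. Taking coordinates reduces this to rational values, for which see \cite[Chapter 9]{BR}.
\end{itemize}

\begin{proof}[Description of Algorithm \ref{algo:unit}]
We first compute a basis $\mathbf f=(f_1,\ldots,f_n)^{\top}$ of the $\Q(z)$-span of the series $f(z^{q^j})$, with its Mahler system. It is also a basis of a stable space $V$, which is preserved by $\sigma$ and $\gamma$. We set $N=n!$, $p=q^N$, $t=z^{1/N}$ and $\beta=\alpha^{1/N}$, and we compute the matrix $P$ such that $\sigma^N\mathbf f=P\mathbf f$.

Suppose that $f(\alpha)$ is a unit. Then $\Q f(\alpha)=D(\alpha)$ for a stable line $D\subset V$. There are at most $n$ stable lines in $V$, so $D$ is fixed by $\sigma^N$ and $\gamma^N$. By Lemma \ref{lem:descent}, it is generated by some $\Pi=\Pi_{r,p}(t)$. We have $\Pi=\mathbf v\mathbf f$ for a row $\mathbf v\in\Q(t)^n$. The relation $\Pi=r\sigma^N\Pi$ gives $\mathbf v=r\sigma^N(\mathbf v)P$, so the row $Y=\mathbf v/\Pi$ satisfies
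\begin{equation}\label{eq:dual}
Y=\sigma^N(Y)P.
\end{equation}
By elimination, we compute for each $i$ a scalar $p$-Mahler operator $\mathcal L_i$ that annihilates the $i$-th coordinate of every solution of \eqref{eq:dual}. If $v_i\neq0$, then $\mathcal L_i$ has the right factor defined by $u=r(t)v_i(t^p)/v_i(t)$.

This leads to the following procedure. For each $\mathcal L_i$ and each class of first-order right factors, take a representative $u$ and divide it by its lowest-order term at $0$. We obtain a function $r'$ with $r'(0)=1$. Replacing $r'(t)$ by $r'(t^{p^j})$ for large $j$, we may assume that it has no zero or pole in the disc $|t|\leq|\beta|$. This gives a finite list of series $\Pi_{r',p}(t)$. If $f(\alpha)$ is a unit, one of them generates $D$. It remains to test, for each of them, whether $f(\beta^N)$ is a nonzero algebraic multiple of $\Pi_{r',p}(\beta)$, which is done by \cite{AF2}. The number $f(\alpha)$ is a unit if and only if one of these tests succeeds.
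\end{proof}

\begin{proof}[Description of Algorithm \ref{algo:auto}]
We run Algorithm \ref{algo:unit}. If $\xi$ is not a unit, then $1/\xi$ is not automatic. Otherwise we obtain $p$, $t$ and $\Pi=\Pi_{r,p}(t)$ such that $\Q\xi=(K\Pi)(\alpha)$. By Lemma \ref{lem:module}(b), there is $s\in\Q(t)$ with $s(0)=1$ such that $B(t)=r(t)s(t)/s(t^p)$ is a polynomial and $\Pi_{B,p}$ is automatic. We find one by enumeration. By the proof of Theorem \ref{th:auto}, $1/\xi$ is automatic if and only if $\Q(t)\Pi_{B,p}^{-1}$ contains an automatic series $\Pi_{C,p}$ with $C\in\Q[t]$.

By Lemma \ref{lem:roots}, the answer is negative unless every zero $\zeta$ of $B$ is a nonperiodic root of unity. Assume that this is the case. Let $T_\zeta$ be the polynomial with constant term $1$ whose zeros are simple and form the finite set $\{\zeta^{p^j}:j\geq1\}$. Then $T_\zeta(t^p)/T_\zeta(t)$ is a polynomial vanishing at $\zeta$. Let $T$ be the product of the $T_\zeta$ over the zeros of $B$, counted with multiplicity. Then
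$$
C_0(t):=\frac{T(t^p)}{T(t)B(t)}
$$
is a polynomial, and $\Pi_{B,p}\Pi_{C_0,p}=1/T$. Consider the ideal
$$
I:=\{U\in\Q[t]: U\,\Pi_{C_0,p}\text{ is automatic}\}.
$$
If $1/\xi$ is automatic, then $I\neq0$. Conversely, assume $I\neq0$. By \eqref{eq:section} and Lemma \ref{lem:module}(a), the module $I\,\Pi_{C_0,p}$ is generated by a series $\Pi_{C,p}=U_0\Pi_{C_0,p}$ with $C\in\Q[t]$, and $1/\xi$ is automatic. So we have to decide whether $I\neq0$.

Suppose $I=(U_0)\neq0$ as above. Let $e=\deg C_0$, and let $\mathbf k$ be the number field generated by the coefficients of $C_0$. The identity $C(t)U_0(t^p)=C_0(t)U_0(t)$ gives $\deg U_0\leq e$. The ideal $I$ is invariant under $\mathrm{Gal}(\Q/\mathbf k)$ and $U_0(0)=1$, so $U_0\in\mathbf k[t]$. Since $U_0=T\,\Pi_{B,p}\Pi_{C,p}$, Lemma \ref{lem:roots} shows that its zeros are roots of unity. Their degree over $\mathbb Q$ is at most $e[\mathbf k:\mathbb Q]$. We can therefore compute, from $C_0$ alone, an integer $N\geq1$ such that $U_0$ divides $(1-t^N)^e$.

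Thus $1/\xi$ is automatic if and only if the series $(1-t^N)^e\,\Pi_{C_0,p}(t)$ has finitely many distinct coefficients. By \eqref{eq:section}, these coefficients form an explicit $p$-regular sequence, so this can be decided.
\end{proof}

\end{document}
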